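\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}
\newenvironment{remark}{\begin{rem}\rm}{\end{rem}}

\def\ZZ{{\mathbf Z}}
\def\RRR{{\mathbf R}}
\def\QQ{{\mathbf Q}}
\def\TT{{\mathbf T}}
\def\Sol{{\mathbf S}}
\def\Ga{\Gamma}
\def\ga{\gamma}
\def\La{\Lambda}
\def\la{\lambda}
\def\eps{\varepsilon}
\def\cG{\mathcal G}
\def\cN{\mathcal N}
\def\cC{\mathcal C}
\def\cZ{\mathcal Z}
\def\cP{\mathcal P}
\def\cK{\mathcal K}
\def\cM{\mathcal M}
\def\fa{\mathfrak a}
\def\fg{\mathfrak g}
\def\fh{\mathfrak h}
\def\fk{\mathfrak k}
\newcommand{\step}[1]{\medskip\noindent$\bullet$ {\it #1 step.}}

\begin{document}

\title[Cocycle superrigidity for affine actions]{Cocycle superrigidity for groups of affine transformations of solenoids and homogeneous spaces}
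\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a finite volume homogeneous space of a connected Lie group. Let $G$ be a semisimple Lie group of real rank at least two acting on $X$ by translations, every simple factor having the spectral gap property. We show that every measurable cocycle of this action, with values in an arbitrary countable group, comes from a covering space of $X$. The same holds for the standard ergodic actions of lattices in simple Lie groups of higher rank and, under a hyperbolicity assumption, for the action on a solenoid of two commuting groups of affine transformations with the spectral gap property. In particular, the action of a product of two non abelian free subgroups of $SL_2(\ZZ)$ on the torus of $2\times2$ matrices is W$^*$-superrigid. The proofs rest on a regularity theorem: over these actions, every measurable cocycle is cohomologous to one which is H\"older continuous in measure.
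\end{abstract}

\maketitle

\section{Introduction}

Let $\La$ be a lattice in a locally compact group $H$, and let $\mu$ be the invariant probability measure on $X=H/\La$. We always assume that
\begin{itemize}
\item either $H$ is a connected Lie group,
\item or $H=\RRR^d\times\prod_{p\mid m}\QQ_p^d$ and $\La=\ZZ[1/m]^d$ for an integer $m\geq1$, so that $X$ is the $m$-adic solenoid $\Sol_m^d$ (the torus $\TT^d$ if $m=1$).
\end{itemize}
An action of a group $\Ga$ on $X$ is \textbf{affine} if $\Ga$ also acts on $H$ by continuous automorphisms $h\mapsto{}^\ga h$ in such a way that
$$\ga(hx)={}^\ga h\,\ga x\qquad\text{for all}\quad \ga\in\Ga,\ h\in H,\ x\in X.$$
Such an action preserves $\mu$. It has the \textbf{spectral gap property} if the space of functions in $L^2(X,\mu)$ with zero mean has no almost invariant vectors.

This property was characterized by Bekka and Guivarc'h \cite{BG} for nilmanifolds and by Bekka and Francini \cite{BF} for solenoids. In both cases it is equivalent to strong ergodicity. For an ergodic action, strong ergodicity says that the coboundaries are closed among the cocycles with values in $\ZZ/2\ZZ$. Our aim is to determine the cocycles themselves, for all countable targets.

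Let $L$ be a countable group. A \textbf{cocycle} is a Borel map $c:\Ga\times X\to L$ such that, for all $\ga,\ga'\in\Ga$, we have $c(\ga\ga',x)=c(\ga,\ga'x)c(\ga',x)$ for almost every $x$. The cocycles
$$c^f(\ga,x)=f(\ga x)^{-1}c(\ga,x)f(x),$$
for $f:X\to L$ measurable, are said to be \textbf{cohomologous} to $c$.

Covering spaces are a source of cocycles. Let $Y\to X$ be a principal $L$-covering, not necessarily connected, and assume that the action of $\Ga$ lifts to a continuous action on $Y$ commuting with $L$. A Borel section $\sigma$ then defines a cocycle by $\ga\sigma(x)=\sigma(\ga x)c(\ga,x)$. We call \textbf{topological} the cocycles obtained in this way, up to null sets.

These cocycles are easy to list when $X$ is a manifold and $\Ga$ is discrete. Let $X^*$ be the universal cover of $X$, and $\Ga^*$ the extension of $\Ga$ by $\pi_1(X)$ which acts on $X^*$. Choosing a lift $X^*\to Y$ of the projection $v\mapsto\bar v$, one sees that the topological cocycles are those of the form
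\begin{equation}\label{E-rho}
c(\bar g,\bar v)=\phi(gv)^{-1}\rho(g)\phi(v)\qquad (g\in\Ga^*,\ v\in X^*),
\end{equation}
where $\rho:\Ga^*\to L$ is a homomorphism and $\phi:X^*\to L$ is measurable. For a group of automorphisms of $\TT^d$, we have $\Ga^*=\Ga\ltimes\ZZ^d$.

Our main result is the following.

\begin{theorem}\label{Theo1}
Let $H$ be a connected Lie group, $\La$ a lattice in $H$, and $X=H/\La$. Let $G$ be a connected semisimple Lie group with finite centre, without compact factors and of real rank at least $2$, acting on $X$ through a continuous homomorphism $G\to H$. Assume that every simple factor of $G$ acts with the spectral gap property. Then every cocycle of $G\curvearrowright(X,\mu)$ with values in a countable group is topological.
\end{theorem}

When $G$ is simple, it has Kazhdan's property (T) and the assumption reduces to ergodicity. By induction, we obtain the following result for lattices.

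\begin{corollary}\label{Cor1}
Let $\Ga$ be a lattice in a connected simple Lie group $G$ with finite centre and of real rank at least $2$, and let $X=H/\La$ be as in Theorem~\ref{Theo1}. Assume that $\Ga$ acts ergodically on $X$, either by translations through a continuous homomorphism $G\to H$, or by automorphisms through a continuous homomorphism $G\to{\rm Aut}(H)$. Then every cocycle of $\Ga\curvearrowright(X,\mu)$ with values in a countable group is of the form \eqref{E-rho}.
\end{corollary}

Zimmer's superrigidity theorem \cite{Zimmer} describes cocycles of these groups with values in algebraic groups, and Furman \cite{Furman99} described those which come from orbit equivalences. The first theorems valid for all countable targets are due to Popa \cite{Popa07,Popa08}; they concern Bernoulli and, more generally, malleable actions. Profinite and compact actions were treated by Ioana \cite{Ioana}, by Furman \cite{Furman11}, and by Gaboriau, Ioana and Tucker-Drob \cite{GIT}.

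The closest earlier result is due to Popa and Vaes \cite{PV11}. They proved Corollary~\ref{Cor1}, for a wider class of targets, in the case of $SL_n(\ZZ)\curvearrowright\TT^n$ with $n\geq5$, together with related results for linear actions of lattices of $SL_n(\RRR)$. Their argument uses the large stabilizers of tuples of vectors in $\RRR^n$. It leaves out $n=3,4$, and it does not apply to a general representation, where generic stabilizers are finite. Corollary~\ref{Cor1} applies to all ergodic actions on tori and nilmanifolds which come from representations of $G$.

For commuting groups, the spectral gap property is enough, and no ambient semisimple group is needed. Call an affine transformation of $\Sol_m^d$ \textbf{hyperbolic} if its linear part, an element of $GL_d(\ZZ[1/m])$, has no eigenvalue of absolute value $1$ in $\mathbf C$ or in $\overline\QQ_p$ for $p\mid m$.

\begin{theorem}\label{Theo2}
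Let $\Ga$ be a countable group acting affinely on $X=\Sol_m^d$ and generated by two commuting subgroups $\Ga_1,\Ga_2$. Assume that
\begin{itemize}
\item[(i)] $\Ga_1$ and $\Ga_2$ act with the spectral gap property;
\item[(ii)] there are hyperbolic elements $a_1\in\Ga_1$ and $a_2\in\Ga_2$ such that $1$ is not an eigenvalue of the linear part of $a_1^{n_1}a_2^{n_2}$ for any $(n_1,n_2)\neq(0,0)$.
\end{itemize}
Then every cocycle of $\Ga\curvearrowright(X,\mu)$ with values in a countable group is topological.
\end{theorem}

Condition (i) is explicit. By \cite{BF}, a group acts on $\Sol_m^d$ with the spectral gap property if and only if the transposes of its linear parts leave invariant no non zero subspace of $\QQ^d$ on which they act as a virtually abelian group.

A free ergodic probability measure preserving action is \textbf{W$^*$-superrigid} if every other such action of a countable group, with an isomorphic crossed product von Neumann algebra, is conjugate to it. We combine Theorem~\ref{Theo2} with the uniqueness of Cartan subalgebras from \cite{PV14}.

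\begin{corollary}\label{Cor2}
Let $\Ga_1,\Ga_2$ be finitely generated non abelian free subgroups of $SL_2(\ZZ)$. The action of $\Ga_1\times\Ga_2$ on $\TT^4=M_2(\RRR)/M_2(\ZZ)$ given by $x\mapsto\ga_1x\ga_2^{-1}$ is W$^*$-superrigid.
\end{corollary}

We know of no earlier W$^*$-superrigid action by automorphisms of a finite dimensional torus.

\begin{remark}
Some spectral gap assumption is necessary. If a finitely generated group acts affinely and ergodically on a torus without spectral gap, the action is not strongly ergodic \cite{BG,BF}. The coboundaries with values in $\ZZ/2\ZZ$ are then not closed, so there are uncountably many cohomology classes, of which only finitely many are topological. We do not know whether (ii) can be dropped from Theorem~\ref{Theo2}, or whether Corollary~\ref{Cor1} holds for lattices in $Sp(n,1)$.
\end{remark}

The main new step is a regularity theorem. For $h\in H$, let $|h|$ be the distance from $h$ to $e$ for a right invariant Riemannian metric or, in the case of a solenoid, the maximum of the norms of the components of $h$. For a cocycle $c$, set
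$$\psi_\ga(h)=\mu\{x\in X\mid c(\ga,hx)\neq c(\ga,x)\}.$$

\begin{theorem}\label{Theo3}
Let $\Ga$ be a finitely generated group acting affinely on $X$. Assume one of the following:
\begin{itemize}
\item[(T)] $\Ga$ has property {\rm (T)} and acts ergodically;
\item[(P)] $\Ga$ is generated by two commuting finitely generated subgroups $\Ga_1,\Ga_2$, each acting with the spectral gap property.
\end{itemize}
Then there exists $\alpha>0$ such that every cocycle with values in a countable group is cohomologous to one which satisfies $\psi_\ga(h)\leq C_\ga|h|^\alpha$ for all $\ga\in\Ga$ and $h\in H$, with constants $C_\ga<\infty$.
\end{theorem}

To prove it, we find a range of scales in which the cocycle hardly oscillates. In that range we compare nearby fibres by a majority vote over $\Ga$, and the spectral gap property shows that the vote is almost always clear. The use of commuting subgroups follows \cite{Popa08}. Rescaling to an isometric action on a Hilbert space is a familiar way of using property (T); see for instance \cite{FM}.

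The H\"older bound provides holonomies along stable subgroups. We assemble them by the geometric method developed for H\"older cocycles of abelian actions \cite{KNT,DK,Vinhage}; see also \cite{Schmidt} for discrete targets.

Section 2 contains the preliminary lemmas. The results stated above are proved in Section 3.

\section{Some preliminary results}

The function $|\cdot|$ is symmetric and subadditive, and the automorphisms $h\mapsto{}^\ga h$ are Lipschitz for it. Under (T) or (P), we fix a finite symmetric generating set $S\ni e$ of $\Ga$ and $B\geq1$ with $|{}^sh|\leq B|h|$ for $s\in S$. There is a constant $C_0$ such that
\begin{equation}\label{E-gap}
\|w\|_2^2\leq C_0\sum_{s\in S}\|w\circ s-w\|_2^2+\Big|\int w\,d\mu\Big|^2\qquad\text{for all}\quad w\in L^2(X,\mu).
\end{equation}
Under (P), we take $S=S_1\cup S_2$ with $S_i$ a symmetric generating set of $\Ga_i$, and we choose $C_0$ so that \eqref{E-gap} holds for $S_1$ and $S_2$ separately.

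\subsection{Lifts of translations}

Fix a countable group $L$. A \textbf{lift} of a measure preserving transformation $T$ of $X$ is a transformation $(x,l)\mapsto(Tx,\phi(x)l)$ of $X\times L$, where $\phi:X\to L$ is measurable and defined up to a null set. The distance between two lifts of $T$ is the measure of the set where the two maps $\phi$ differ. This distance is complete and invariant under composition with lifts on either side.

A cocycle $c$ amounts to a homomorphic choice of lifts
$$\tilde\ga(x,l)=(\ga x,c(\ga,x)l).$$
Passing to a cohomologous cocycle conjugates all of them by one lift of the identity.

Let $\cN$ be the group of lifts of the identity, and set $\hat h(x,l)=(hx,l)$ for $h\in H$. The group $\cG=\cN\rtimes H$ consists of the pairs formed by an element $h\in H$ and a lift $y$ of its action on $X$. We write $y$ for such a pair, and $\|y\|$ for the distance from $y$ to $\hat h$. Then $\cG$ is a Polish group, in which $y\to e$ means that $|h|+\|y\|\to0$. Conjugation by $\tilde\ga$ is a continuous automorphism of $\cG$ lying over $h\mapsto{}^\ga h$.

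For $\ga\in\Ga$, let $\cZ(\ga)$ be the centralizer of $\tilde\ga$ in $\cG$, and set
$$\cC(\ga)=\{y\in\cG\mid \lim_{n\to+\infty}\tilde\ga^ny\tilde\ga^{-n}=e\},\qquad \cP(\ga)=\cZ(\ga)\cC(\ga).$$
These are subgroups, since $\cZ(\ga)$ normalizes $\cC(\ga)$. We call a subgroup $\cK$ of $\cG$ \textbf{separated} if $\|\phi\|\in\{0,1\}$ for every $\phi\in\cK\cap\cN$.

\begin{lemma}\label{Lem-Sep}
{\rm (i)} If $\phi\in\cN$ commutes with lifts of an ergodic family of transformations, then $\|\phi\|\in\{0,1\}$.

{\rm (ii)} We have $\cC(\ga)\cap\cN=\{e\}$. If $\ga$ is ergodic, then $\cP(\ga)$ is separated.
\end{lemma}
\begin{proof}
Conjugating $\phi$ by a lift of $T$ moves the set $\{\phi\neq e\}$ by $T$. This proves (i) and the first assertion of (ii). Let $zy\in\cN$ with $z\in\cZ(\ga)$ and $y\in\cC(\ga)$. The image of $y$ in $H$ is both fixed and contracted by $\ga$, so it is trivial. Hence $y=e$, and (i) applies to $z$.
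\end{proof}

\begin{lemma}\label{Lem-Stable}
Let $a\in\Ga$ satisfy $\psi_a(h)\leq C|h|^\alpha$ for all $h\in H$. Every $h$ such that $\sum_{n\geq0}|{}^{a^n}h|^\alpha<\infty$ has a unique lift $\tilde h\in\cC(a)$, and $\|\tilde h\|\leq C\sum_{n\geq0}|{}^{a^n}h|^\alpha$.
\end{lemma}
\begin{proof}
Set $h_n={}^{a^n}h$ and $y_n=\tilde a^{-n}\hat h_n\tilde a^n$. The distance between $\tilde a\hat h_n$ and $\hat h_{n+1}\tilde a$ is $\psi_a(h_n)$, and so is the distance between $y_n$ and $y_{n+1}$. Therefore $y_n$ converges to a lift $\tilde h$ of $h$ with $\|\tilde a^k\tilde h\tilde a^{-k}\|\leq C\sum_{n\geq k}|h_n|^\alpha$ for all $k\geq0$. Uniqueness follows from Lemma~\ref{Lem-Sep}.
\end{proof}

By uniqueness, $h\mapsto\tilde h$ is multiplicative, and it is equivariant under all elements commuting with $a$.

The next lemma is a version of the local rigidity argument of \cite{Popa07,Popa08}; see also \cite{Furman11}.

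\begin{lemma}\label{Lem-Central}
Assume {\rm (T)} or {\rm (P)}. Every $z\in H$ which is fixed by $\Ga$ and close enough to $e$ has a lift $\tilde z$ commuting with all the $\tilde\ga$'s, such that $\|\tilde z\|\to0$ as $z\to e$.
\end{lemma}
\begin{proof}
Set $\eps=\max_{s\in S}\psi_s(z)$, which tends to $0$ as $z\to e$. Let $\Ga$ act on $X\times L$ by $(x,l)\mapsto(\ga x,c(\ga,zx)\,l\,c(\ga,x)^{-1})$. The unit vector $\xi=\mathbf 1_{X\times\{e\}}$ of $L^2(X\times L)$ satisfies $\|\ga\xi-\xi\|^2=2\psi_\ga(z)$.

We claim that $\sup_\ga\psi_\ga(z)=O(\eps)$. Under (T), this follows from the existence of a Kazhdan constant. Under (P), let $E_\ga=\{x\mid c(\ga,zx)\neq c(\ga,x)\}$. For $g\in\Ga_2$ and $s\in S_1$, the identity $c(g,sx)c(s,x)=c(s,gx)c(g,x)$ gives
$$s^{-1}E_g\bigtriangleup E_g\subset E_s\cup g^{-1}E_s.$$
By \eqref{E-gap}, $\mu(E_g)(1-\mu(E_g))=O(\eps)$ uniformly in $g\in\Ga_2$. Now $\mu(E_e)=0$, and $\mu(E_g)$ changes by at most $\eps$ when $g$ is multiplied by a generator. For small $\eps$, it follows that $\mu(E_g)=O(\eps)$ on $\Ga_2$. The same holds on $\Ga_1$, hence on $\Ga_1\Ga_2=\Ga$.

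The circumcentre $\xi_0\geq0$ of the orbit of $\xi$ is invariant, and $\|\xi_0-\xi\|^2=O(\eps)$. The set of $x$ such that $\xi_0(x,\cdot)$ attains its maximum at a unique point $\phi(x)$ is invariant. It contains the set where $\|\xi_0(x,\cdot)-\delta_e\|<1/2$, which has measure $1-O(\eps)$ and on which $\phi=e$. By ergodicity, $\phi$ is defined almost everywhere. It satisfies $\phi(\ga x)c(\ga,x)=c(\ga,zx)\phi(x)$, so we can take $\tilde z(x,l)=(zx,\phi(x)l)$.
\end{proof}

\subsection{Local homomorphisms and coverings}

Assume that $H$ is a Lie group with Lie algebra $\fh$. For a subgroup $\cK$ of $\cG$, let $\fk(\cK)$ be the set of $U\in\fh$ such that $r\mapsto\exp rU$ lifts to a continuous one-parameter subgroup of $\cK$. We call the latter a lift of $U$.

\begin{lemma}\label{Lem-Lie}
Let $\cK$ be separated. Then every $U\in\fk(\cK)$ has a unique lift in $\cK$, and $\fk(\cK)$ is a subalgebra. These lifts are induced by a continuous local homomorphism into $\cK$ of the connected Lie subgroup with Lie algebra $\fk(\cK)$. In particular, commuting vectors have commuting lifts.
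\end{lemma}
\begin{proof}
Two lifts of $U$ differ by a continuous path in $\cK\cap\cN$ starting at $e$, so they are equal. The set $\fk(\cK)$ is invariant under ${\rm Ad}(\exp rU)$ for $U\in\fk(\cK)$. Its linear span is therefore a subalgebra; let $K$ be the corresponding connected Lie subgroup, with its Lie group topology.

Choose a basis of the span inside $\fk(\cK)$. Multiplying the lifts of the basis vectors, we obtain, in coordinates of the second kind, a continuous section $\sigma$ with values in $\cK$ on a neighbourhood of $e$ in $K$. For $h,h'$ close to $e$, the element $\sigma(hh')^{-1}\sigma(h)\sigma(h')$ of $\cK\cap\cN$ has norm less than $1$, so it is trivial. Thus $\sigma$ is a local homomorphism, and it provides a lift for every vector of the span.
\end{proof}

In the next lemma, $H$ is again of either kind.

\begin{lemma}\label{Lem-Cover}
Let $O\to H$ be a homomorphism of second countable locally compact groups which is a local isomorphism, with $O$ transitive on $X$. Assume that it lifts to a continuous homomorphism $\Sigma:O\to\cG$.

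{\rm (i)} There are a principal $L$-covering $Y\to X$ with a continuous action of $O$ and a measurable isomorphism $X\times L\to Y$ over $X$, equivariant for $O$ and $L$.

{\rm (ii)} If $\tilde\ga\Sigma(h)\tilde\ga^{-1}=\Sigma({}^\ga h)$ for all $h$ close to $e$, then $\tilde\ga$ coincides almost everywhere with a homeomorphism of $Y$.
\end{lemma}
\begin{proof}
Write $X=O/\Delta$, with $\Delta$ discrete. By Mackey's description of the cocycles of a transitive action \cite[4.2.13 and Appendix B]{Zimmer}, the cocycle defined by $\Sigma$ comes from a homomorphism $\Delta\to L$. This gives (i), with $Y=O\times_\Delta L$.

Near a given point of $Y$, choose a continuous local lift $\ga_0$ of $\ga$ which intertwines the small translations $h$ and ${}^\ga h$. Write $\tilde\ga(y)=\ga_0(y)l(y)$ with $l(y)\in L$. The map $l$ is almost everywhere invariant under small translations, hence almost everywhere constant near the given point. The same applies to $\tilde\ga^{-1}$, and (ii) follows.
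\end{proof}

\subsection{Averaging at a given scale}

For small $t>0$, let $\kappa_t$ be the probability measure on $H$ with density proportional to $e^{-|h|/t}$. It is symmetric, as $H$ is unimodular. The volume of a ball of radius $r\leq1$ is comparable to a fixed power of $r$, and volumes grow at most exponentially. Hence there are $\delta_0>0$ and $D\geq1$ such that
\begin{equation}\label{E-double}
\int e^{|h|/2t}\,d\kappa_t(h)\leq D\qquad\text{for all}\quad 0<t\leq\delta_0.
\end{equation}
Let ${}^s\kappa$ be the image of a measure $\kappa$ under $h\mapsto{}^sh$. For $n\geq1$, set
$$\cM_n(t)=\{{}^s\kappa_t,\ {}^s\kappa_{t/n}\mid s\in S\}.$$

The next lemma finds a scale at which a vector splits into a slowly varying part and a rapidly oscillating part.

\begin{lemma}\label{Lem-Scale}
For $n\geq1$ and $\eta>0$, there exists $M$ with the following property. Let $\pi$ be a unitary representation of $H$, let $\xi$ be a vector and $\delta\leq\delta_0$, and set $E=\int\|\pi(h)\xi-\xi\|^2d\kappa_\delta(h)$. Then there are $t\in[\delta/M,\delta]$ and a decomposition $\xi=\xi'+\xi''$ such that, for all $\kappa\in\cM_n(t)$,
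$$\int\|\pi(h)\xi'-\xi'\|^2d\kappa(h)\leq\eta E\qquad\text{and}\qquad\|\pi(\kappa)\xi''\|^2\leq\eta E.$$
\end{lemma}
\begin{proof}
Implicit constants may depend on $n$. Let $\kappa\in\cM_n(t)$ have density $k$. For every vector $\zeta$, we have
$$(\pi(h)-1)\pi(\kappa)\zeta=\int\big(k(h^{-1}h')-k(h')\big)\big(\pi(h')\zeta-\zeta\big)\,dh',$$
and $|k(h^{-1}h')-k(h')|\leq(e^{nB|h|/t}-1)k(h')$. Let $N$ be large and $\kappa'\in\cM_n(t')$ with $t'\leq t/N$. By \eqref{E-double}, $\int(e^{nB|h|/t}-1)^2d\kappa'(h)=O(N^{-2})$. Therefore
\begin{equation}\label{E-smooth}
\int\|(\pi(h)-1)\pi(\kappa)\zeta\|^2d\kappa'(h)\leq O(N^{-2})\int\|\pi(h)\zeta-\zeta\|^2d\kappa(h).
\end{equation}
In particular, $(\pi(\kappa')-1)\pi(\kappa)$ and its adjoint $\pi(\kappa)(\pi(\kappa')-1)$ have norm $O(1/N)$.

Set $t_j=\delta N^{-2j}$, $A_j=\pi(\kappa_{t_j})$ and $T_j=A_{j+1}-A_j$. The $T_j$'s are self-adjoint of norm at most $2$, and $\|T_iT_j\|=O(1/N)$ for $|i-j|\geq2$. For $J\geq1$, the positive operator $T=\sum_{j=1}^JT_{2j}^2$ therefore satisfies $\|T\|^2\leq4\|T\|+O(J^2/N)$. So $\|T\|\leq5$ if $N$ is large in terms of $J$.

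Let $\zeta=\xi-A_0\xi$, so that $\|\zeta\|^2\leq E$. There is $j\leq2J$ with $\|T_j\zeta\|^2\leq5E/J$. Set
$$t=t_j/N,\qquad\xi'=A_0\xi+A_j\zeta,\qquad\xi''=\zeta-A_j\zeta.$$
For $\kappa\in\cM_n(t)$, \eqref{E-smooth} gives $\int\|\pi(h)\xi'-\xi'\|^2d\kappa(h)=O(E/N^2)$. Moreover
$$\pi(\kappa)\xi''=\pi(\kappa)(1-A_{j+1})\zeta+\pi(\kappa)T_j\zeta$$
has norm at most $(O(1/N)+\sqrt{5/J})\sqrt E$. It remains to choose $J$ and then $N$ large enough.
\end{proof}

We also need to attach to every point a nearby point, in a nearly locally constant way. This is a form of the correlated sampling of \cite{KT}.

\begin{lemma}\label{Lem-Anchor}
For $t\leq\delta_0$, there is a jointly measurable random map $q:X\to X$ such that, for all $x\in X$ and $h\in H$, the law of $q(x)$ is $\kappa_t*\delta_x$ and
$$\mathbf P\big(q(hx)\neq q(x)\mid q(x)\big)\leq2|h|/t.$$
\end{lemma}
\begin{proof}
The density $k(x,z)$ of $\kappa_t*\delta_x$ with respect to $\mu$ is proportional to the sum of $e^{-|h'|/t}$ over the $h'$ such that $h'x=z$. Hence $k(hx,z)/k(x,z)$ lies between $e^{-|h|/t}$ and $e^{|h|/t}$.

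Let $(z_i,\tau_i)$ be a Poisson process on $X\times(0,\infty)$ with intensity $d\mu\,d\tau$, and let $q(x)$ be the point $z_i$ which minimizes $\tau_i/k(x,z_i)$. For fixed $x$, these ratios form a Poisson process of rate $1$, marked by independent points of law $\kappa_t*\delta_x$. The quotient of the smallest ratio by the second smallest is thus uniform on $[0,1]$ and independent of $q(x)$. If this quotient is less than $e^{-2|h|/t}$, then $q(hx)=q(x)$.
\end{proof}

\section{Proofs of the theorems and their corollaries}

\subsection{Proof of Theorem~\ref{Theo3}}

We measure the oscillation of a cocycle at scale $\delta$ by
$$r_\delta(c)=\sum_{s\in S}\int\psi_s\,d\kappa_\delta.$$
It tends to $0$ with $\delta$. Averaging the inequality $\psi_s(h)\leq\psi_s(h')+\psi_s(h'h)$ over $h'$ gives $\psi_s(h)\leq2e^{|h|/\delta}\int\psi_s\,d\kappa_\delta$. With the cocycle identity and \eqref{E-double}, we obtain
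\begin{align}
\psi_\ga(h)&\leq2k\,e^{B^{k-1}|h|/\delta}\,r_\delta(c)&&\text{for }\ga\in S^k,\label{E-word}\\
r_{\delta'}(c)&\leq2D\,r_\delta(c)&&\text{for }\delta'\leq\delta/2.\label{E-mono}
\end{align}

\begin{proposition}\label{Pro-Improve}
Assume {\rm (T)} or {\rm (P)}. There are $\eps_0>0$, $M>1$ and $C$ with the following property. If $c$ is a cocycle with values in a countable group $L$, if $\delta\leq\delta_0$ and $0<\eps\leq\eps_0$, and if $r_\delta(c)\leq\eps$, then there is $f:X\to L$ such that
$$\mu\{f\neq e\}\leq C\eps\qquad\text{and}\qquad r_{\delta/M}(c^f)\leq\eps/2.$$
\end{proposition}

Let us first deduce the theorem. Choose $\delta$ with $r_\delta(c)\leq\eps_0$. By induction, we find cocycles $c_0=c$ and $c_{j+1}=c_j^{f_j}$ with
$$r_{\delta/M^j}(c_j)\leq2^{-j}\eps_0\qquad\text{and}\qquad\mu\{f_j\neq e\}\leq2^{-j}C\eps_0.$$
By the Borel--Cantelli lemma, the product $f_0f_1\cdots f_j$ is almost everywhere eventually constant; let $f$ be its limit. The maps $c^f(\ga,\cdot)$ and $c_j(\ga,\cdot)$ differ on a set of measure $O(2^{-j})$. By \eqref{E-word}, the cocycle $c^f$ satisfies $\psi_\ga(h)=O(2^{-j})$ for $|h|\leq\delta/M^j$, with a constant depending on $\ga$. This is Theorem~\ref{Theo3}, with $\alpha=\log2/\log M$.

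\begin{proof}[Proof of Proposition~\ref{Pro-Improve}]
Set $C_n=8nD|S|^{2n}$. Let $M_n'$ be the constant of Lemma~\ref{Lem-Scale} for $n$ and $\eta=1/(nC_n)$, and let $M_n=4nB^nM_n'$.

Assume that the proposition is false. For every $n$, there is then a counterexample $(L,c,\delta,\eps)$ for the constants $\eps_0=1/n$, $M=M_n$, $C=n$. We omit the index $n$ from these data. The symbols $O$ and $o$ refer to $n\to\infty$; they may depend on any elements of $\Ga$, or measures on $\Ga$, which have been fixed.

For $\ga\in\Ga$ and $x,y\in X$, set
$$p_\ga(x,y)=c(\ga,y)^{-1}c(\ga,x).$$
Then $p_e=e$ and, almost everywhere,
\begin{equation}\label{E-p}
p_\ga(x,y)p_\ga(z,x)=p_\ga(z,y),\qquad p_{\ga s}(x,y)=c(s,y)^{-1}p_\ga(sx,sy)c(s,x).
\end{equation}
Set also $u_{\ga,\ga'}(x)=c(\ga,x)c(\ga',x)^{-1}$. Observe that $u_{\ga s,\ga's}(x)=u_{\ga,\ga'}(sx)$, and that
$$p_\ga(x,y)=p_{\ga'}(x,y)\quad\Longleftrightarrow\quad u_{\ga,\ga'}(x)=u_{\ga,\ga'}(y).$$
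Let $\pi$ be the representation of $H$ by translations on $L^2(X,\ell^2(L))$, and let $\xi_{\ga,\ga'}$ be the unit vector $x\mapsto\delta_{u_{\ga,\ga'}(x)}$. We write $|\cdot|$ for norms in the fibres. For a symmetric probability measure $\kappa$ on $H$, let $\mu_\kappa$ be the law of $(x,hx)$, where $x$ and $h$ are independent with laws $\mu$ and $\kappa$. It is symmetric, and its image under $s\times s$ is $\mu_{{}^s\kappa}$.

\step{First} We choose the scale.

Apply Lemma~\ref{Lem-Scale}, at scale $\delta/(2B^n)$, to the direct sum of the vectors $\xi_{\ga,\ga'}$ for $\ga,\ga'\in S^n$. By \eqref{E-word} and \eqref{E-double}, we have $E\leq C_n\eps$. We obtain $t$ with
$$2n\delta/M_n\leq t\leq\delta/(2B^n),$$
and decompositions $\xi_{\ga,\ga'}=\xi'_{\ga,\ga'}+\xi''_{\ga,\ga'}$ for which the two errors in the lemma are at most $\eps/n$. By \eqref{E-word}, for fixed $\ga$ and large $n$,
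\begin{equation}\label{E-point}
\psi_\ga(h)\leq O(\eps)\,e^{|h|/(2Bt)}\qquad\text{for all}\quad h\in H.
\end{equation}

From now on, $\kappa$ denotes any element of $\cM_n(t)$, and the estimates are uniform in $\kappa$. Fix $\ga,\ga'$ and write $\xi=\xi_{\ga,\ga'}$. We have
\begin{equation}\label{E-low}
\|\pi(\kappa)\xi-\xi'\|^2=o(\eps),\qquad\int\|\pi(h)\xi'-\xi'\|^2d\kappa(h)=o(\eps).
\end{equation}
By \eqref{E-point}, $\int\|\pi(h)\xi-\xi\|^2d\kappa(h)=O(\eps)$, so that $\|\xi''\|^2=O(\eps)$. Since $\|\pi(\kappa)\xi''\|^2=o(\eps)$, it follows that
\begin{equation}\label{E-high}
\begin{split}
\mu_\kappa\{p_\ga\neq p_{\ga'}\}&=\tfrac12\int\|\pi(h)\xi-\xi\|^2d\kappa(h)\\
&=\tfrac12\int\|\pi(h)\xi''-\xi''\|^2d\kappa(h)+o(\eps)=\|\xi''\|^2+o(\eps).
\end{split}
\end{equation}

\step{Second} We pass to a limiting kernel on $\Ga$.

After extracting a subsequence, we may assume that
$$K(\ga,\ga')=\lim_n\eps^{-1}\mu_\kappa\{p_\ga\neq p_{\ga'}\}$$
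exists for all $\ga,\ga'$. By \eqref{E-high}, it does not depend on $\kappa$. Comparing $\kappa_t$ with ${}^s\kappa_t$, we obtain $K(\ga s,\ga's)=K(\ga,\ga')$ for $s\in S$; thus $K$ is right invariant. It satisfies the triangle inequality. It is conditionally of negative type, because the indicator function of $\{p_\ga\neq p_{\ga'}\}$ equals $\frac12|\delta_{p_\ga}-\delta_{p_{\ga'}}|^2$.

Define functions on $X$ with values in $[0,1]$ by
$$F_{\ga,\ga'}(x)=\kappa_t\{h\mid p_\ga(x,hx)\neq p_{\ga'}(x,hx)\}=1-\langle(\pi(\kappa_t)\xi)(x),\xi(x)\rangle,$$
where $\xi=\xi_{\ga,\ga'}$. By \eqref{E-low}, replacing $\kappa_t$ by ${}^s\kappa_t$ changes $F_{\ga,\ga'}$ by $o(\sqrt\eps)$ in $L^2$. Hence
\begin{equation}\label{E-F1}
\|F_{\ga s,\ga's}-F_{\ga,\ga'}\circ s\|_2^2=o(\eps)\qquad\text{for}\quad s\in S.
\end{equation}
The probability vector $(\pi(\kappa_t)\xi)(x)$ has mass $1-F_{\ga,\ga'}(x)$ at the point $u_{\ga,\ga'}(x)$. Its squared distance to $\xi(x)$ is therefore at most $2F_{\ga,\ga'}(x)^2$. With \eqref{E-low} and \eqref{E-high}, this gives
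\begin{equation}\label{E-F2}
\tfrac12K(\ga,\ga')\eps-o(\eps)\leq\|F_{\ga,\ga'}\|_2^2\leq\int F_{\ga,\ga'}\,d\mu=K(\ga,\ga')\eps+o(\eps).
\end{equation}

\step{Third} We claim that $K$ is bounded.

Under (T), this is the Delorme--Guichardet theorem \cite[Chapter 2]{BHV}. Assume (P), and let $g\in\Ga_2$ and $s\in S_1$. Since $gs=sg$, the triangle inequality gives
$$|F_{gs,s}-F_{g,e}|\leq F_{sg,g}+F_{s,e}.$$
As $K(sg,g)=K(s,e)$, we deduce from \eqref{E-F1} and \eqref{E-F2} that
$$\|F_{g,e}\circ s-F_{g,e}\|_2^2\leq4K(s,e)\eps+o(\eps).$$
Apply \eqref{E-gap} for $S_1$ to $F_{g,e}$. The square of its mean is $O(\eps^2)=o(\eps)$. By \eqref{E-F2}, we obtain
$$K(g,e)\leq8C_0\sum_{s\in S_1}K(s,e).$$
So $K(\cdot,e)$ is bounded on $\Ga_2$, on $\Ga_1$ by symmetry, and hence on $\Ga$.

\step{Fourth} We compare nearby fibres by a majority vote.

Fix $\eta>0$, to be chosen at the end. Write $K(\ga,\ga')=\|v_\ga-v_{\ga'}\|^2$ for points $v_\ga$ of a Hilbert space. Right translations induce affine isometries of the closed affine span of these points, and fix the circumcentre of the bounded set $\{v_\ga\}$. The circumcentre lies in the closed convex hull. So there is a finitely supported probability measure $\nu$ on $\Ga$ with
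$$\Big\|\sum_\ga\nu(\ga)(v_{\ga s}-v_\ga)\Big\|^2\leq\eta\qquad\text{for all}\quad s\in S.$$
Define probability vectors on $L$ by
$$b^s(x,y)=\sum_\ga\nu(\ga)\delta_{p_{\ga s}(x,y)},\qquad b=b^e.$$
The norm of a linear combination whose coefficients sum to zero is determined by the mutual distances of the points. Therefore
\begin{equation}\label{E-b}
\int|b^s-b|^2d\mu_\kappa\leq2\eta\eps+o(\eps).
\end{equation}

Let $\Phi(x,y)$ be the element of $L$ to which $b(x,y)$ gives mass more than $1/2$, if there is one, and let $\Phi(x,y)=e$ otherwise. Call $(x,y)$ \emph{clear} if $|b(x,y)|^2>3/4$. In that case $\Phi(x,y)$ has mass more than $3/4$. By \eqref{E-p}, we have the following two facts.
\begin{itemize}
\item[(a)] If $(z,x)$, $(x,y)$ and $(z,y)$ are clear, then $\Phi(x,y)\Phi(z,x)=\Phi(z,y)$.
\item[(b)] If $(x,y)$ is clear and $|b^s-b|(x,y)<1/4$, then $\Phi(sx,sy)c(s,x)=c(s,y)\Phi(x,y)$.
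\end{itemize}
Moreover, $\Phi(x,y)\neq e$ implies that $\nu\{\ga\mid p_\ga(x,y)\neq e\}>1/2$. By \eqref{E-point},
\begin{equation}\label{E-Phi}
\mu\{x\mid\Phi(x,hx)\neq e\}\leq O(\eps)\,e^{|h|/(2Bt)}.
\end{equation}

\step{Fifth} We claim that, for a constant $C_1$ independent of $\eta$ and $n$,
\begin{equation}\label{E-clear}
\mu_\kappa\{(x,y)\text{ is not clear}\}\leq C_1\eta\eps+o(\eps).
\end{equation}

Indeed, set $W=\sum_{\ga,\ga'}\nu(\ga)\nu(\ga')F_{\ga,\ga'}$. For $s\in S$, we have
$$\sum_{\ga,\ga'}\nu(\ga)\nu(\ga')F_{\ga s,\ga's}(x)=\int\big(1-|b^s(x,hx)|^2\big)\,d\kappa_t(h).$$
Since $\big||b^s|^2-|b|^2\big|\leq2|b^s-b|$, it follows from \eqref{E-F1} and \eqref{E-b} that $\|W\circ s-W\|_2^2\leq8\eta\eps+o(\eps)$. The mean of $W$ is $O(\eps)$. So \eqref{E-gap} yields
$$\|W\|_2^2\leq8C_0|S|\eta\eps+o(\eps).$$

Let $\Xi=\bigoplus_{\ga,\ga'}\sqrt{\nu(\ga)\nu(\ga')}\,\xi_{\ga,\ga'}$ and $\overline\Xi=\pi(\kappa_t)\Xi$. Then
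$$|\Xi(x)-\Xi(y)|^2=2\big(1-|b(x,y)|^2\big),\qquad|\Xi(x)-\overline\Xi(x)|^2\leq2W(x),$$
the second relation following from the first by convexity. By \eqref{E-low}, we also have $\int|\overline\Xi(x)-\overline\Xi(y)|^2d\mu_\kappa=o(\eps)$.

If $(x,y)$ is not clear, then $|\Xi(x)-\Xi(y)|>3/5$. In that case $W(x)\geq1/50$, or $W(y)\geq1/50$, or $|\overline\Xi(x)-\overline\Xi(y)|\geq1/5$. The claim follows from Chebyshev's inequality.

\step{Sixth} We construct $f$.

Let $q$ be the random map of Lemma~\ref{Lem-Anchor} at scale $t$, and set
$$f(x)=\Phi(q(x),x).$$
If $x$ has law $\mu$, then $(q(x),x)$ has law $\mu_{\kappa_t}$. By \eqref{E-Phi}, $\mathbf E\,\mu\{f\neq e\}=O(\eps)$. We claim that, for $\kappa={}^s\kappa_{t/n}$ with $s\in S$,
\begin{equation}\label{E-f}
\mathbf E\,\mu_\kappa\{(x,y)\mid f(y)\neq\Phi(x,y)f(x)\}\leq3C_1\eta\eps+o(\eps).
\end{equation}

Indeed, assume that $f(y)\neq\Phi(x,y)f(x)$, where $y=hx$. If $q(x)=q(y)$, then by (a) one of the pairs $(q(x),x)$, $(x,y)$, $(q(y),y)$ is not clear. By \eqref{E-clear}, this has probability at most $3C_1\eta\eps+o(\eps)$.

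If $q(x)\neq q(y)$, we only use that one of $f(x)$, $f(y)$, $\Phi(x,y)$ differs from $e$. By Lemma~\ref{Lem-Anchor}, the event that $q(x)\neq q(y)$ and $f(x)\neq e$ has probability at most
$$O(\eps)\int\frac{2|h|}t\,d\kappa(h)=O(\eps/n).$$
The same bound holds for $f(y)$, by symmetry. By \eqref{E-Phi}, the event that $q(x)\neq q(y)$ and $\Phi(x,y)\neq e$ has probability at most
$$O(\eps)\int\frac{2|h|}t\,e^{|h|/(2Bt)}d\kappa(h)=O(\eps/n).$$
This proves \eqref{E-f}.

\step{Seventh} We reach a contradiction.

Assume that $f(y)=\Phi(x,y)f(x)$, that $f(sy)=\Phi(sx,sy)f(sx)$, and that the conclusion of (b) holds. Then
$$c^f(s,y)=f(sx)^{-1}\Phi(sx,sy)^{-1}c(s,y)\Phi(x,y)f(x)=c^f(s,x).$$
By \eqref{E-b}, \eqref{E-clear} and \eqref{E-f}, it follows that $\mathbf E\,r_{t/n}(c^f)\leq C_2\eta\eps+o(\eps)$, with $C_2$ independent of $\eta$ and $n$. By Markov's inequality, some realization of $f$ satisfies both
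$$\mu\{f\neq e\}=O(\eps)\qquad\text{and}\qquad r_{t/n}(c^f)\leq3C_2\eta\eps+o(\eps).$$
Since $\delta/M_n\leq t/(2n)$, \eqref{E-mono} gives $r_{\delta/M_n}(c^f)\leq6DC_2\eta\eps+o(\eps)$. Take $\eta=1/(24DC_2)$. For large $n$, we obtain $\mu\{f\neq e\}\leq n\eps$ and $r_{\delta/M_n}(c^f)\leq\eps/2$. This contradicts the choice of the counterexamples.
\end{proof}

\subsection{Proof of Theorem~\ref{Theo1}}

We may assume that $X$ is not a point. The Lie algebra $\fg$ of $G$ then embeds in $\fh$. The homomorphism $g\mapsto\tilde g$ from $G$ to $\cG$ is Borel, hence continuous.

Let $\fa$ be a maximal split abelian subalgebra of $\fg$, set $A=\exp\fa$, and let $\fh=\bigoplus_\la\fh_\la$ be the decomposition into weight spaces of $\fa$. Every simple factor of $G$ is ergodic. By Moore's theorem \cite[2.2.15]{Zimmer}, every element generating an unbounded subgroup of $G$ is therefore ergodic.

\step{First} We claim that $G$ has a finitely generated subgroup $\Ga$ which satisfies (T) or (P) and contains an element $a=k\exp\tau_0$. Here $k$ lies in a compact subgroup centralizing $A$, and $\tau_0\in\fa$ satisfies $\la(\tau_0)\neq0$ for all non zero weights $\la$.

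If $G$ is simple, let $\Ga$ be a lattice of $G$. It has property (T), and it is ergodic by Moore's theorem. Its image in the adjoint group is Zariski dense. By \cite{Benoist}, the closed cone spanned by the Jordan projections of its elements has non empty interior. So some $a\in\Ga$ has its Jordan projection outside the kernels of the non zero weights, which include the roots. After conjugating $\Ga$, the element $a$ has the required form.

If $G$ is not simple, write $G=G_1G_2$ with $G_1,G_2$ commuting non trivial connected normal subgroups. Choose a suitable $\tau_0$ and write $a=\exp\tau_0=a_1a_2$ with $a_i\in G_i$. Let $\Ga_i$ be generated by $a_i$ and by a lattice in one simple factor of $G_i$. A unitary representation of a connected simple Lie group with finite centre which has no almost invariant vectors has none for any closed non amenable subgroup \cite[Theorem C]{Shalom}. Hence $\Ga=\Ga_1\Ga_2$ satisfies (P).

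\medskip
By Theorem~\ref{Theo3}, we may replace $c$ by a cohomologous cocycle for which $\psi_a$ and $\psi_{a^{-1}}$ are $O(|h|^\alpha)$.

\step{Second} We lift the non zero weight spaces.

Let $U\in\fh_\la$ with $\la\neq0$. One of $a$, $a^{-1}$ contracts $\exp\RRR U$ exponentially, so Lemma~\ref{Lem-Stable} provides a continuous one-parameter group $\tilde U(r)$ lifting $\exp rU$. Since $A$ commutes with $a$, conjugation by the lift of $\exp\tau$, for $\tau\in\fa$, sends $\tilde U(r)$ to $\tilde U(e^{\la(\tau)}r)$. Thus $\tilde U$ takes its values in $\cC(\exp\tau)$ if $\la(\tau)<0$, and in $\cZ(\exp\tau)$ if $\la(\tau)=0$.

\step{Third} Let $\cZ$ be the centralizer in $\cG$ of the lifts of all elements of $A$; it is separated. We claim that $\fk(\cZ)=\fh_0$.

Indeed, write $\fh=\fh^G\oplus\fh'$, where $\fh^G$ is the space of fixed vectors and $\fh'$ is a $\fg$-submodule with $[\fg,\fh']=\fh'$. Since $G$ has no compact factors, $\fg$ is generated by its root spaces $\fg_\beta$. So $\fh'=\sum_\beta[\fg_\beta,\fh']$. Taking the components of weight zero, we obtain
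$$\fh_0=\fh^G+\sum_{\la\neq0}[\fh_\la,\fh_{-\la}].$$

Let $U\in\fh^G$. By Lemma~\ref{Lem-Central}, for small $r$ the element $\exp rU$ has a lift in $\cZ(a)$ which tends to $e$ as $r\to0$. As $\cZ(a)$ is separated, these lifts form a local one-parameter group, and $U\in\fk(\cZ(a))$. The algebra $\fk(\cZ(a))$ also contains $\fa$. By Lemma~\ref{Lem-Lie}, the lift of $U$ commutes with the lifts of $A$. So $U\in\fk(\cZ)$.

Let $U\in\fh_\la$ and $U'\in\fh_{-\la}$ with $\la\neq0$. Since $\dim\fa\geq2$, there is $\tau\neq0$ with $\la(\tau)=0$. The group $\cZ(\exp\tau)$ is separated, and the algebra $\fk(\cZ(\exp\tau))$ contains $U$, $U'$ and $\fa$. It therefore contains $[U,U']$, which commutes with $\fa$. As before, $[U,U']\in\fk(\cZ)$. This proves the claim.

\medskip
Every weight vector, including those of weight zero, now has a distinguished lift.

\step{Fourth} We claim that these lifts are induced by a continuous local homomorphism $\Sigma$ from $H$ to $\cG$.

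For $\tau\in\fa\setminus\{0\}$, let $P_\tau$ and $N_\tau$ be the connected Lie subgroups with Lie algebras $\bigoplus_{\la(\tau)\leq0}\fh_\la$ and $\bigoplus_{\la(\tau)<0}\fh_\la$. The separated group $\cP(\exp\tau)$ contains the distinguished lifts of all weight vectors tangent to $P_\tau$. By Lemma~\ref{Lem-Lie}, they are induced by a local homomorphism $\sigma_\tau$ of $P_\tau$. Two of the $\sigma_\tau$'s agree near $e$ on the connected subgroup tangent to their common weight spaces.

The product map $P_\tau\times N_{-\tau}\to H$ is a local diffeomorphism at $(e,e)$. We can thus define a continuous map near $e$ in $H$ by
$$\Sigma_\tau(pp')=\sigma_\tau(p)\sigma_{-\tau}(p')\qquad(p\in P_\tau,\ p'\in N_{-\tau}).$$
This formula remains true for all small $p'\in P_{-\tau}$, because $\sigma_\tau$ and $\sigma_{-\tau}$ agree on the subgroup tangent to $\bigoplus_{\la(\tau)=0}\fh_\la$.

If $\tau'$ is close to $\tau$, then $P_{\tau'}\subset P_\tau$ and $P_{-\tau'}\subset P_{-\tau}$, so $\Sigma_{\tau'}=\Sigma_\tau$ near $e$. Since $\fa\setminus\{0\}$ is connected, the germ $\Sigma$ of $\Sigma_\tau$ does not depend on $\tau$.

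By construction, $\Sigma(ph)=\sigma_\tau(p)\Sigma(h)$ for small $p\in P_\tau$ and $h\in H$. Using this for both $\tau$ and $-\tau$, we obtain, for small $p\in P_\tau$ and $p'\in N_{-\tau}$,
$$\Sigma(pp'h)=\sigma_\tau(p)\sigma_{-\tau}(p')\Sigma(h)=\Sigma(pp')\Sigma(h).$$
So $\Sigma$ is a local homomorphism.

\step{Fifth} We conclude.

The map $\Sigma$ extends to a continuous homomorphism on the universal cover $H^*$ of $H$. Let $U\in\fg_\beta$. Since $g\mapsto\tilde g$ is continuous, the lift of $\exp rU$ given by the cocycle lies in $\cC(a)$ or in $\cC(a^{-1})$. It is therefore the distinguished lift. As the root subgroups generate the universal cover $G^*$ of $G$, the homomorphisms
$$G^*\to G\to\cG\qquad\text{and}\qquad G^*\to H^*\to\cG$$
coincide.

By Lemma~\ref{Lem-Cover}, the action of $G^*$ on $X\times L$ is isomorphic to a continuous action on a principal $L$-covering $Y$ of $X$. The kernel of $G^*\to G$ acts trivially almost everywhere on $Y$, hence everywhere. So $c$ is topological. $\square$

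\subsection{Proof of Corollary~\ref{Cor1}}

The induced $G$-space $G\times_\Ga X$ is ergodic. It equals $(G\times H)/(\Ga\times\La)$ in the case of translations, with $G$ acting diagonally, and $(G\ltimes H)/(\Ga\ltimes\La)$ in the case of automorphisms.

By Theorem~\ref{Theo1}, the induced bundle $G\times_\Ga(X\times L)$ is measurably isomorphic to a $G$-equivariant principal $L$-covering $Y$ of $G\times_\Ga X$. We have $Y=G\times_\Ga Y_0$, where $Y_0$ is the restriction of $Y$ to $X$. Lifted to $G\times X\times L$, the isomorphism has the form $(g,y)\mapsto(g,\theta_g(y))$. By $G$-equivariance and Fubini's theorem, $\theta_g$ is almost everywhere independent of $g$. It is thus a $\Ga$-equivariant isomorphism from $X\times L$ to $Y_0$, and the cocycle is topological. $\square$

\subsection{Proof of Theorem~\ref{Theo2}}

Each $\Ga_i$ has a finitely generated subgroup which contains $a_i$ and acts with the spectral gap property. By Theorem~\ref{Theo3}, we may assume that $\psi_{a_1}$ and $\psi_{a_1^{-1}}$ are $O(|h|^\alpha)$.

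Write $a^n=a_1^{n_1}a_2^{n_2}$ for $n\in\ZZ^2$. Decompose $H=\prod_\la V_\la$, where $\la$ runs through finitely many real linear forms on $\ZZ^2$. Here $V_\la$ is the product, over the local factors of $H$, of the sums of the generalized joint eigenspaces on which the eigenvalues of $a^n$ have absolute value $e^{\la(n)}$. By hyperbolicity, no $\la$ vanishes at $(1,0)$ or at $(0,1)$.

\step{First} Lemma~\ref{Lem-Stable}, applied to $a_1$ or $a_1^{-1}$, gives a continuous homomorphism $v\mapsto\tilde v$ from $V_\la$ to $\cG$, equivariant under all the $a^n$'s. Its image lies in $\cC(a^n)$ whenever $\la(n)<0$.

If $\la$ and $\la'$ are not negatively proportional, both are negative at some $n$. The commutator of the lifts of $v\in V_\la$ and $v'\in V_{\la'}$ then belongs to $\cC(a^n)\cap\cN$, so it is trivial.

\step{Second} We claim that, for every $\la$, the subgroup $V'=\prod_{\la'\notin\RRR\la}V_{\la'}$ has dense image in $X$.

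Otherwise, a non trivial character of $X$ vanishes on $V'$. The characters of $X$ are given by the linear forms with coefficients in $\ZZ[1/m]$. So the space $E$ of rational linear forms which vanish on all the local components of $V'$ is non zero. It is invariant under the $a^n$'s.

Let $\chi:\ZZ^2\to F^*$ be a joint eigenvalue on $E$, where $F$ is a number field. For a place $w$ of $F$, the linear form $\log|\chi(\cdot)|_w$ is proportional to $\la$ if $w$ is archimedean or divides $m$, and it is zero otherwise. Hence $\chi$ has bounded height on the infinite set $\{n\in\ZZ^2\mid|\la(n)|\leq1\}$. By Northcott's theorem, $\chi$ is not injective. This contradicts (ii).

\step{Third} We claim that the lifts define a continuous homomorphism $\Sigma$ on an open subgroup $O$ of $H$.

Let $\la,\la'$ be negatively proportional, and let $v\in V_\la$ and $v'\in V_{\la'}$. By the first step, $[\tilde v,\tilde v']\in\cN$ commutes with the lifts of the factors of $V'$. By the second step, $V'$ acts ergodically on $X$. So $\|[\tilde v,\tilde v']\|\in\{0,1\}$, by Lemma~\ref{Lem-Sep}. This number depends continuously on $(v,v')$ and vanishes at $(0,0)$. It therefore vanishes on $O_\la\times O_{\la'}$, where $O_\la$ is the product of the real part of $V_\la$ with a small compact open subgroup of its non archimedean part. We take $O=\prod_\la O_\la$.

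\step{Fourth} We conclude.

Let $\ga\in\Ga_2$. As $\ga$ commutes with $a_1$, its lift normalizes $\cC(a_1)$ and $\cC(a_1^{-1})$. By the uniqueness of lifts in these groups, we have
$$\tilde\ga\Sigma(v)\tilde\ga^{-1}=\Sigma({}^\ga v)$$
for small $v$ in the stable or the unstable subgroup of $a_1$, hence for all small $v$. Using $a_2$, we obtain the same relation for $\ga\in\Ga_1$, and so for all $\ga\in\Ga$.

The image of $O$ in the connected group $X$ is an open subgroup, so $O$ is transitive on $X$. Lemma~\ref{Lem-Cover} shows that $c$ is topological. $\square$

\subsection{Proof of Corollary~\ref{Cor2}}

Set $\Ga=\Ga_1\times\Ga_2$ and $X=\TT^4$. The group $\Ga$ is torsion free. It acts faithfully and irreducibly on $M_2(\QQ)$, and essentially freely on $X$.

Let us check the assumptions of Theorem~\ref{Theo2}. As a $\Ga_i$-module, the dual of $M_2(\QQ)$ is a sum of two faithful irreducible modules, so (i) follows from the criterion of \cite{BF}. Choose a hyperbolic $a_1\in\Ga_1$, and let $F$ be the real quadratic field generated by its eigenvalues. The length spectrum of a non elementary Fuchsian group does not lie in a discrete subgroup of $\RRR$ \cite{Dalbo}. Since the unit group of $F$ has rank one, some hyperbolic $a_2\in\Ga_2$ has its eigenvalues outside $F$. The eigenvalues of $a_1$ and $a_2$ are then multiplicatively independent, and (ii) holds.

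Let $L\curvearrowright(Z,\mu')$ be a free ergodic probability measure preserving action with the same crossed product. For a product of non abelian free groups, $L^\infty(X)$ is the unique Cartan subalgebra of $L^\infty(X)\rtimes\Ga$ up to unitary conjugacy \cite{PV14}. By Singer's theorem \cite{Singer}, there is an orbit equivalence $\theta:X\to Z$. Define a cocycle by $\theta(\ga x)=c(\ga,x)\theta(x)$.

By Theorem~\ref{Theo2}, $c$ has the form \eqref{E-rho} with $\Ga^*=\Ga\ltimes\ZZ^4$. The map $\Theta:\RRR^4\to Z$ given by $\Theta(v)=\phi(v)\theta(\bar v)$ satisfies
$$\Theta(gv)=\rho(g)\Theta(v)\qquad\text{for all}\quad g\in\Ga^*.$$
Moreover, $\RRR^4$ is a countable union of Borel sets on which $\Theta$ is injective and measure preserving. Outside a null set, two points with the same image lie in the same $\Ga^*$-orbit. Since $L$ acts freely, the fibres of $\Theta$ are the orbits of $\Delta=\ker\rho$. So $\Delta$ has a fundamental domain in $\RRR^4$, of volume $\mu'(\Theta(\RRR^4))\leq1$.

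Assume that $\Delta$ contains an element with linear part $\ga\neq e$. Then $\Delta_0=\Delta\cap\ZZ^4$ contains $(\ga-1)\ZZ^4$ and is $\Ga$-invariant. By irreducibility, it has finite index in $\ZZ^4$. The infinite group $\Delta/\Delta_0$ then acts on the torus $\RRR^4/\Delta_0$, preserving a finite measure and admitting a fundamental domain. This is impossible.

Hence $\Delta\subset\ZZ^4$, and the volume bound forces $\Delta=\ZZ^4$. So $\Theta$ induces an isomorphism $X\to Z$ and $\rho$ induces an embedding $\Ga\to L$. As $\Theta$ maps $\Ga$-orbits onto $L$-orbits and $L$ acts freely, this embedding is onto. The two actions are conjugate. $\square$

\end{document}
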